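\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Ka}{\mathcal{K}}
\newcommand{\Oa}{\mathcal{O}}
\newcommand{\Sa}{\mathcal{S}}
\newcommand{\Za}{\mathcal{Z}}
\DeclareMathOperator{\mom}{MoM}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title{On the moments of moments of the two-dimensional Coulomb gas:\\ a Gaussian comparison principle}
\author{Claude}
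\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the growth of the moments of moments of the characteristic polynomial of the two-dimensional Coulomb gas, for real exponents. For inverse temperatures $0<\beta\le 2$, which include the complex Ginibre ensemble, we obtain the leading term in the subcritical, critical and supercritical regimes. The critical coefficient is given by the Liouville reflection coefficient, confirming for these models the two-dimensional prediction of Keating and Wong. For every $\beta>0$ we obtain the order of magnitude, as well as Fisher--Hartwig estimates which are uniform under arbitrary merging of the singularities. All of this rests on an analogue of Kahane's comparison principle between the gas and a Gaussian field. Its error is multiplicative, stays bounded at the microscopic scale, and vanishes on every larger scale.
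\end{abstract}

\section{Introduction}

\subsection{Moments of moments in one and two dimensions}
Let $P_N$ be the characteristic polynomial of a random matrix. Its moments of moments are the $k$-th moments of the partition function $\int |P_N|^{2s}$. As $k$ and $s$ increase they are governed by ever rarer peaks of $|P_N|$. For Haar-distributed unitary matrices, Fyodorov and Keating \cite{FK} predicted a transition at $ks^2=1$ from the growth $N^{ks^2}$ to the growth $N^{k^2s^2-k+1}$.

On the circle much of this picture is now rigorous. Integer values of $k$ were studied in \cite{CK,BK,Fa}, and Keating and Wong \cite{KW} found, for integer $k$, the coefficient of $N\log N$ on the critical line. For circular $\beta$-ensembles, Assiotis and Najnudel \cite{AN} have treated the supercritical regime for all integer and a range of real $k$, and Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} the critical line for all real $k>1$. These proofs use exact structures of the circular ensembles.

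This article concerns the planar problem. For $\beta>0$, the two-dimensional Coulomb gas is the probability measure on $\CC^N$ with density proportional to
\begin{equation}\label{eq:gas}
\prod_{i<j}|z_i-z_j|^{\beta}\prod_{j=1}^N e^{-\frac{\beta}{2}N|z_j|^2}.
\end{equation}
Its points fill the unit disc $\DD$, and for $\beta=2$ they are the eigenvalues of a complex Ginibre matrix. We put
\[
P_N(z)=\prod_{j=1}^N(z-z_j),\qquad H_N(z)=\log|P_N(z)|-\frac N2(|z|^2-1).
\]
Fix an open disc $D$ with $\overline D\subset\DD$ and a continuous function $g>0$ on $\DD$. For $k,s>0$ we study
\[
\mom_{\beta,N}(k,s):=\EE\left[\left(\int_D g(z)\,|P_N(z)|^{2s}e^{-sN(|z|^2-1)}\,dz\right)^{k}\right],
\]
where $dz$ is the area measure.

When $\beta=2$, the asymptotics of $\EE|P_N(z)|^{2s}$ are due to Webb and Wong \cite{WW}; see \cite{DS,BDHK,CL} for joint moments and for convergence to Gaussian multiplicative chaos (GMC). When $\beta\ne2$ no integrable structure is available. Smooth linear statistics are asymptotically Gaussian \cite{LS18,BBNY,Se}. The work closest to ours is that of Lambert, Lebl\'e and Zeitouni \cite{LLZ}, who estimated exponential moments of a regularised version of $H_N$, proved that its exponential converges to GMC, and deduced the leading order of the maximum. We are not aware of critical or supercritical asymptotics in the planar literature for any non-integer $k$, even when $\beta=2$.

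\subsection{The multiplicative chaos heuristic}
Let $X$ be the centred Gaussian field on $\DD$ with covariance $-\log|z-w|$. Fix a smooth radial probability density $\rho$ supported in $\DD$, and write
\[
\rho_\epsilon=\epsilon^{-2}\rho(\cdot/\epsilon),\qquad X_\epsilon=X*\rho_\epsilon,\qquad H_{N,\epsilon}=H_N*\rho_\epsilon .
\]
For $0<\gamma<2$ the measures $M_{\gamma,\epsilon}(dz)=e^{\gamma X_\epsilon(z)-\frac{\gamma^2}{2}\EE[X_\epsilon(z)^2]}dz$ converge to the GMC measure $M_\gamma$, whose positive moments are finite exactly for $k<4/\gamma^2$.

In our setting, the proposal of \cite{KW} is to replace $H_N$ by $\beta^{-1/2}X_\epsilon$ with $\epsilon=N^{-1/2}$. Keating and Wong computed the critical moment of regularised chaos in dimensions one and two, the second case being motivated by the Ginibre ensemble. They conjectured that it gives the true leading term for models which are Gaussian on all mesoscopic scales. Above the critical line they argued that the Gaussian model may keep the right order, but cannot give the right coefficient.

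Convergence in law cannot justify this replacement, because the critical and supercritical moments are carried by events of vanishing probability. Expansion into joint moments is only possible for integer $k$. What is needed is a direct comparison of non-linear functionals of the two fields, with a \emph{multiplicative} error.

\subsection{Setting and main results}
Throughout we write
\[
\sigma=s/\sqrt\beta,\qquad \gamma=2\sigma,
\]
and $A\asymp B$ means that $A/B$ stays between two positive constants for all large $N$.

\begin{theorem}\label{theo:main}
Let $0<\beta\le2$. There are constants $\kappa_\beta(s),\,c_\beta(k,s)\in(0,\infty)$, independent of $D$ and $g$, such that the following hold as $N\to\infty$.
\begin{itemize}
\item[(i)] If $\sigma<1$ and $0<k<\sigma^{-2}$, then
\[
\mom_{\beta,N}(k,s)\sim\kappa_\beta(s)^k\,\EE\left[\left(\int_Dg\,dM_\gamma\right)^k\right]N^{k\sigma^2}.
\]
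\item[(ii)] If $\sigma<1$ and $k=\sigma^{-2}$, then
\[
\mom_{\beta,N}(k,s)\sim\frac{\pi^{k-1}}{\Gamma(k-1)}\left[\frac{\Gamma(\frac1k)}{\Gamma(1-\frac1k)}\,\kappa_\beta(s)\right]^k\left(\int_Dg^k\right)N\log N .
\]
\item[(iii)] If $k>\max(\sigma^{-2},\sigma^{-1})$, then
\[
\mom_{\beta,N}(k,s)\sim c_\beta(k,s)\left(\int_Dg^k\right)N^{k^2\sigma^2-k+1}.
\]
\end{itemize}
For the Ginibre ensemble $\kappa_2(s)=(2\pi)^{s/2}/G(1+s)$, where $G$ is the Barnes function.

For every $\beta>2$, the moments in these three regimes are $\asymp N^{k\sigma^2}$, $\asymp N\log N$ and $\asymp N^{k^2\sigma^2-k+1}$ respectively.
\end{theorem}

The constants are expressed through the infinite-volume gas in \eqref{eq:kappa} and \eqref{eq:c}. The theorem is deduced from the next one, which is a rigorous form of the GMC heuristic at every temperature. Consider functionals of a field $\phi$ of the form
\begin{equation}\label{eq:F}
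F(\phi)=\exp f\left(\log\int e^{q_1\phi}d\mu_1,\ \dots,\ \log\int e^{q_p\phi}d\mu_p\right),
\end{equation}
and put $\alpha_\beta=\frac1\beta-\frac14$.

\begin{theorem}\label{theo:comp}
Let $\beta>0$, let $\Ka\subset\DD$ be compact, and let $p\in\mathbb N$, $\Lambda\ge1$, $\eta\in(0,1]$. There are $C$ and $N_0$, depending only on these data and on $\rho$, with the following property. Suppose that $\mu_1,\dots,\mu_p$ are non-zero finite positive measures on $\Ka$, that $q_j\in[-\Lambda,\Lambda]$, and that the first and second derivatives of $f\in C^2(\RR^p)$ are bounded by $\Lambda$. Then for $N\ge N_0$ and $\eta N^{-1/2}\le\epsilon\le\epsilon_0:=\frac12\mathrm{dist}(\Ka,\partial\DD)$,
\begin{equation}\label{eq:comp}
\left|\log\frac{\EE\left[F(H_{N,\epsilon}-\alpha_\beta)\right]}{\EE\left[F(\beta^{-1/2}X_\epsilon)\right]}\right|\le C\,(\epsilon\sqrt N)^{-1/12}.
\end{equation}
\end{theorem}

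Note that $f$ and the $\mu_j$ may depend on $N$ in any way. At $\epsilon=N^{-1/2}$ the smoothing can be removed at the price of a bounded factor.

\begin{corollary}\label{cor:main}
Let $\beta>0$.
\begin{itemize}
\item[(i)] For all $k,s>0$ we have $\mom_{\beta,N}(k,s)\asymp\EE\big[\big(\int_De^{\gamma X_{1/\sqrt N}(z)}dz\big)^k\big]$.
\item[(ii)] For fixed $s_1,\dots,s_p\ge0$, uniformly for $w_1,\dots,w_p$ in a compact subset of $\DD$,
\[
\EE\Big[\prod_{j}|P_N(w_j)|^{2s_j}\Big]\asymp\prod_jN^{s_j^2/\beta}e^{s_jN(|w_j|^2-1)}\prod_{i<j}\left(|w_i-w_j|\vee N^{-1/2}\right)^{-4s_is_j/\beta}.
\]
\end{itemize}
\end{corollary}

Part (ii) is the planar counterpart of the estimate of Fahs \cite{Fa} for Toeplitz determinants with merging singularities.

\subsection{Interpretation of results: the microscopic scale}
If $\epsilon\sqrt N\to\infty$, however slowly, then by Theorem \ref{theo:comp} all moments of moments of $H_{N,\epsilon}-\alpha_\beta$ are asymptotic to their Gaussian counterparts. This holds in every regime and for every $\beta$. Everything non-Gaussian in Theorem \ref{theo:main} therefore comes from distances of order $N^{-1/2}$. Up to and including the critical line, no single microscopic region carries a positive fraction of the integral, and the local structure averages out to the factor $\kappa_\beta(s)$. Above that line one such region carries nearly everything.

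The assumption $\beta\le2$ is used only to exclude the coexistence of phases with different local statistics. The asymptotics (i)--(iii) are proved for every $\beta$ which is regular in the sense of Definition \ref{def:reg}. We do not know which $\beta>2$ are regular. We also do not identify a leading coefficient in the frozen region $\sigma\ge1$, $k\le1/\sigma$, where our only statement is Corollary \ref{cor:main}(i).

\subsection{Main idea}
Kahane's interpolation \cite{Ka} uses Gaussianity only through integration by parts. It is known in other settings that approximate identities of this kind can take its place; see \cite{NPV}, and \cite{LLW} for Stein's method for log-gases. For the Coulomb gas the natural candidate is the Ward identity \cite{Jo,AHM}. Its main error is the anisotropy or angle term of \cite{LS18,BBNY}, which is the shear stress of the gas. To obtain a multiplicative comparison we must show that this term is small under the gas \emph{reweighted by $F$}, and such a weight is not a perturbation of the external potential. We prove two estimates for all weights whose logarithm is a Lipschitz function of the smoothed field in the supremum norm.

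The first says that the field oscillates by $\Oa(\log R)$ over $R$ interparticle distances. It plays the role of the local laws of \cite{AS}. Resampling one particle, in the spirit of \cite{Am,Th}, shows that each particle sits where the field is almost maximal. The non-degeneracy argument for the obstacle problem \cite{Ca} then controls the field between the particles.

The second bounds the shear stress. A linear flow which turns an ellipse inside itself preserves area and has constant shear. If the mean stress in the ellipse were large, running this flow in one of its two directions would lower the energy at no cost in entropy.

\paragraph{Organisation of the paper.}
\begin{itemize}
\item Section \ref{sec:prelim} fixes notation and collects the Gaussian and deterministic tools.
\item Section \ref{sec:proofs} proves the oscillation bound, then Theorem \ref{theo:comp}, Corollary \ref{cor:main} and Theorem \ref{theo:main}, in this order.
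\item The appendices prove two auxiliary facts: the localisation of supercritical Gaussian moments, and a law of large numbers for local observables.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The gas in microscopic variables}
Let $n=\sqrt N$, which is always assumed large, and let $x_j=nz_j$, $q=2s$ and $\lambda(x)=\log|x|$. The density of $\mathbf x=(x_j)$ is proportional to $e^{-\beta\Ha}$, where
\[
\Ha=-\frac12\sum_{i\ne j}\lambda(x_i-x_j)+\frac12\sum_j|x_j|^2 .
\]
Define
\[
m=\pi^{-1}1_{B(0,n)}dx,\qquad \nu=\sum_j\delta_{x_j}-m,\qquad h=\lambda*\nu .
\]
Then $\nu(\CC)=0$, $\Delta h=2\pi\nu$, and $h(nz)=H_N(z)$ on $\DD$. We have $\lambda*m=\frac12|x|^2-\zeta+c_N$ for a constant $c_N$, where $\zeta=0$ on $B(0,n)$ and
\[
\zeta(x)=\tfrac12(|x|^2-N)-N\log(|x|/n)\ge\tfrac12(|x|-n)^2\qquad(|x|\ge n).
\]
Write $\lambda_r=\lambda*\rho_r$ and $h_r=h*\rho_r$, with $h_0=h$. By Newton's theorem, $\lambda_r$ increases with $r$ and $0\le\lambda_r(x)-\lambda(x)\le\log^+(r/|x|)$. Consequently
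\begin{equation}\label{eq:moll}
|\nabla^j\lambda_r(x)|\le C_j(r+|x|)^{-j}\quad(j\ge1),\qquad h_{r'}\le h_r+r^2/2\quad(0\le r'\le r).
\end{equation}

We fix $\Ka$ and $\eta$ as in Theorem \ref{theo:comp}. The constants $C,c>0$ may depend on $\beta,\Ka,\eta,\rho$, on $D$ and $g$, and on the exponents and Lipschitz bounds in play. They never depend on $N$.

\subsection{Gaussian multiplicative chaos}
The Gaussian counterpart of $h_r$ is $\Phi_r(a)=\beta^{-1/2}X_{r/n}(a/n)$. Its covariances are
\[
\EE[\Phi_r(a)\Phi_{r'}(b)]=C_{r,r'}(a-b),\qquad C_{r,r'}=\beta^{-1}\left(\log n-\lambda_r*\rho_{r'}\right).
\]
Besides Gaussian integration by parts and the Cameron--Martin formula, we use the following known results.

\begin{lemma}\label{lem:gauss}
\begin{itemize}
\item[(i)] \textup{(\cite{Ka}; see \cite[Section 2.1]{KW})} If the covariances of two continuous centred Gaussian fields $\phi$ differ by at most $C$, then for $k\in\RR$ the two values of $\EE[(\int e^{q\phi}d\mu)^k]$ agree up to a factor depending only on $C,q,k$.
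\item[(ii)] \textup{(\cite{RV,Be})} If $\gamma<2$ and $0<k<4/\gamma^2$, then $\EE[(\int_Dg\,dM_{\gamma,\epsilon})^k]\to\EE[(\int_Dg\,dM_\gamma)^k]\in(0,\infty)$ as $\epsilon\to0$.
\item[(iii)] \textup{(\cite[Theorem 1.1]{KW})} If $\gamma<2$ and $k=4/\gamma^2$, then as $\epsilon\to0$
\[
\EE\left[\left(\int_Dg\,dM_{\gamma,\epsilon}\right)^k\right]\sim\frac{2\pi^{k-1}}{\Gamma(k-1)}\left[\frac{\Gamma(\frac1k)}{\Gamma(1-\frac1k)}\right]^k\left(\int_Dg^k\right)\log\frac1\epsilon .
\]
\end{itemize}
\end{lemma}

The constant in (iii) is $\frac{\gamma^2}2(k-1)^2\overline C_{\gamma,2}$, with the reflection coefficient $\overline C_{\gamma,2}$ written out in terms of $k$. The next lemma is proved in Appendix \ref{app:loc}.

\begin{lemma}\label{lem:loc}
Let $k>\max(\sigma^{-2},\sigma^{-1})$ and $\Za(U)=\int_{U\cap nD}e^{q\Phi_\eta}$. Uniformly in $a\in nD$ and in sets $U\subset B(a,1)\cap nD$ of area at least $1$,
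\begin{equation}\label{eq:loc1}
\EE\left[e^{q\Phi_\eta(a)}\Za(U)^{k-1}\right]\asymp N^{k^2\sigma^2}.
\end{equation}
If $k>1$ let $\theta=k-1$, and if $k<1$ let $\theta\in(0,1)$ be small enough. Then for all $R\ge1$,
\begin{equation}\label{eq:loc2}
\EE\left[e^{q\Phi_\eta(a)}\Za(B(a,1))^{k-1-\theta}\Za(B(a,R)^c)^{\theta}\right]\le CR^{-c}N^{k^2\sigma^2}.
\end{equation}
\end{lemma}

\subsection{Local observables}
By a \emph{local observable} we mean a bounded function $\Theta$ of a point configuration which is continuous for the vague topology, depends only on the points in a fixed bounded set, and is invariant under rotations about $0$. We write $\Theta(a)$ for its value at $\{x_j-a\}_j$.

Let $\mathcal F_\beta$ be the free energy of Lebl\'e and Serfaty \cite{LS17} on stationary point processes. It is the sum of $\beta/2$ times the expected renormalised energy, with background density $1/\pi$, and the specific relative entropy. It is affine and attains its minimum.

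\begin{definition}\label{def:reg}
We call $\beta$ regular if, for each local observable $\Theta$, all minimisers of $\mathcal F_\beta$ give $\Theta$ the same expectation. This expectation is then denoted by $\mathbf E[\Theta]$.
\end{definition}

The definition allows rotational symmetry to be broken. The following lemma is derived from known results in Appendix \ref{app:lln}.

\begin{lemma}\label{lem:lln}
Every $\beta\in(0,2]$ is regular. If $\beta$ is regular and $\Theta$ is a local observable, then, with $R$ running through the powers of $2$,
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\frac1N\,\EE\int_{B(0,n)}\left|\frac1{R^2}\int_{a+[0,R]^2}\Theta(b)\,db-\mathbf E[\Theta]\right|da=0 .
\]
\end{lemma}

\subsection{Some estimates}
Integrals against $\nu$ will be controlled by the quantity
\[
\Omega(a,R)=1+\osc_{B(a,R+5)}h_\eta ,
\]
where $\osc=\sup-\inf$. For a function $\phi$ of one or two planar variables, $\phi^*$ denotes the supremum of $|\phi|$ when each variable is moved by at most $1$.

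\begin{lemma}\label{lem:det}
Let $a\in n\Ka$, $B=B(a,R)$ and $\Omega=\Omega(a,R)$. The functions below are assumed smooth and bounded together with their derivatives.
\begin{itemize}
\item[(i)] For $x\in B(a,R+1)$ we have $|\nu|(B(x,2))\le C\Omega$.
\item[(ii)] If $\phi$ is harmonic outside $B$, then $|\int\phi\,d\nu|\le C\Omega\int(\Delta\phi)^*$.
\item[(iii)] If $K(x,y)$ is harmonic in each variable when that variable lies outside $B$, then $|\iint K\,d\nu\,d\nu|\le C\Omega^2\iint(\Delta_x\Delta_yK)^*$.
\item[(iv)] For $1\le L\le n/2$ we have $|\nu|(\{|x|\ge n-L\})\le CnL\,\Omega(a,2n)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), test $2\pi\nu*\rho_\eta=\Delta(h_\eta-h_\eta(a))$ against a non-negative bump function which equals $1$ on $B(x,3)$ and is supported in $B(x,4)$. Since $h-h_\eta=(\lambda-\lambda_\eta)*\nu$, it follows that $\int_{B(x,1)}|h-h_\eta(a)|\le C\Omega$.

In (ii), boundedness forces $\int\Delta\phi=0$ and $\phi=\frac1{2\pi}\lambda*\Delta\phi+\text{const}$. Hence $\int\phi\,d\nu=\frac1{2\pi}\int(h-h_\eta(a))\Delta\phi$, which gives the bound. For (iii), use this identity in each variable in turn. For (iv), apply (ii) to a radial function which rises from $0$ at radius $n-L-1$ to $1$ at radius $n-L$, and use $|\nu|=\nu+2m$.
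\end{proof}

\section{Main proofs}\label{sec:proofs}
A positive function $W$ on $\CC^N$ is called an \emph{admissible weight} if
\[
|\log W(\mathbf x)-\log W(\mathbf x')|\le\Lambda'\sup_{r\ge\eta}\|h_r-h_r'\|_\infty\qquad\text{for all }\mathbf x,\mathbf x',
\]
where $h'$ is the field of $\mathbf x'$ and $\Lambda'$ is a fixed constant. By \eqref{eq:moll}, moving one particle from $x$ to $y$ changes $W$ by a factor of at most $(2+|x-y|)^C$. We write $\PP_W$ and $\EE_W$ for the law of the gas reweighted by $W/\EE[W]$. All estimates below depend on $W$ only through $\Lambda'$.

\subsection{Warm-up: the oscillation of the field}

\begin{proposition}\label{prop:osc}
For admissible $W$, $a\in n\Ka$, $R\ge2$ and $t\ge0$,
\[
\PP_W(\Omega(a,R)>t)\le CR^Ce^{-ct},\qquad\PP_W\big(\max_j\zeta(x_j)>t\big)\le Cn^Ce^{-ct}.
\]
Moreover, for any point $y$, possibly depending on $(x_i)_{i\ne j}$,
\begin{equation}\label{eq:close}
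\EE_W\left[\log^+\frac1{|x_j-y|}\,\Big|\,(x_i)_{i\ne j}\right]\le C\,\PP_W\left(|x_j-y|\le2\,\big|\,(x_i)_{i\ne j}\right).
\end{equation}
\end{proposition}

\begin{proof}
Let $V_j(x)=\sum_{i\ne j}\lambda(x-x_i)-\frac12|x|^2$. Given the other particles, $x_j$ has a density $\pi_j\propto We^{\beta V_j}$. Since $\Delta V_j\ge-2$, the mean of $V_j$ over $B(y,\varrho)$ is at least $V_j(y)-\varrho^2/4$. Jensen's inequality therefore gives
\begin{equation}\label{eq:resample}
\pi_j(x)\le C(2+|x-y|)^Ce^{\beta(V_j(x)-V_j(y))}\int_{B(y,1)}\pi_j .
\end{equation}
The case $y=x$ implies \eqref{eq:close}. We shall also use the identity
\begin{equation}\label{eq:hV}
h_\eta+c_N=(V_j+\zeta)*\rho_\eta+\lambda_\eta(\cdot-x_j).
\end{equation}
Suppose that $V_j\le S$ on $B(x_j,2)$ and $V_j(x_j)\ge S-t$. Then $\int_{B(x_j,2)}(S-V_j)\le4\pi(1+t)$, and \eqref{eq:hV} yields
\begin{equation}\label{eq:near}
h_\eta+c_N\ge S-C(1+t)\qquad\text{on }\overline B(x_j,1).
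\end{equation}

\paragraph{Step 1: the whole plane.}
The function $V_j+\zeta$ is subharmonic outside $\overline B(0,n)$ and tends to $-\infty$. Its maximum $S_j$ is thus attained at some $y\in\overline B(0,n)$, and $V_j(y)=S_j$. On the set $\{V_j<S_j-t\}$ we have $V_j-S_j\le-\frac12(t+\zeta)$. Integrating \eqref{eq:resample} over this set shows that, outside an event of probability $Cn^Ce^{-\beta t/2}$, we have $V_j(x_j)\ge S_j-t$ for all $j$. In particular $\zeta(x_j)\le t$ for all $j$, which is the second claim.

On the Riemann sphere, $h_\eta$ is subharmonic outside $\overline B(0,n+1)$ and superharmonic outside $\bigcup_j\overline B(x_j,1)$. Its maximum is therefore attained in the first set and its minimum in the second. On the good event, \eqref{eq:hV} gives $\max h_\eta+c_N\le S_j+C\log(n+t)$ for every $j$, while \eqref{eq:near} gives $\min h_\eta+c_N\ge S_j-C(1+t)$ for some $j$. Hence
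\begin{equation}\label{eq:global}
\PP_W\big(\osc_\CC h_\eta\ge t\big)\le Cn^Ce^{-ct}.
\end{equation}

\paragraph{Step 2: from one scale to the next.}
Write $B_R=B(a,R)$ and $o(R)=\osc_{B_R}h_\eta$. Assume $R\ge3$ and $B_{5R}\subset B(0,n)$. We work on the event $\{o(4R)<R^2/16\}$. Testing $\Delta h_\eta$ against a bump function at scale $R$ shows that $B_{3R}$ then contains at most $Q=CR^2$ particles.

Now let $S_j=\max_{\overline B_{2R}}V_j$, and call $j$ \emph{bad} if $x_j\in\overline B_{R+1}$ and $V_j(x_j)<S_j-t$. By \eqref{eq:resample},
\[
\PP_W\left(j\text{ is bad}\mid(x_i)_{i\ne j}\right)\le CR^Ce^{-\beta t}\,\PP_W\left(x_j\in B_{3R}\mid(x_i)_{i\ne j}\right).
\]
Multiply by the indicator that at most $Q-1$ of the other particles lie in $B_{3R}$, take expectations and sum over $j$. The probability that $B_{3R}$ contains at most $Q$ particles and some index is bad is then at most $CQR^Ce^{-\beta t}$.

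Suppose that no index is bad, and let $y\in B_{R/2}$. On the boundary of $B(y,R/2)$, the function $h_\eta(x)+\frac14|x-y|^2$ exceeds its value at $y$. Its Laplacian is $-1$ outside the discs $\overline B(x_j,1)$. Its minimum over $\overline B(y,R/2)$ is therefore attained in one of these discs, with $x_j\in\overline B_{R+1}$. For this $j$, \eqref{eq:near} gives $h_\eta(y)+c_N\ge S_j-C(1+t)$, and \eqref{eq:hV} gives $h_\eta+c_N\le S_j+C\log R$ on $B_R$. Thus $o(R/2)\le C(t+\log R)$. Replacing $R$ by $2R$, we have shown that for $2\le R\le cn$
\begin{equation}\label{eq:rec}
\PP_W(o(R)\ge t)\le CR^Ce^{-ct}+\PP_W\left(o(8R)\ge(8R)^2/256\right).
\end{equation}

\paragraph{Step 3: iteration.}
For $R\ge cn$, \eqref{eq:rec} holds without its last term, by \eqref{eq:global}. Taking $t=R^2/256$ and iterating gives $\PP_W(o(R)\ge R^2/256)\le Ce^{-cR^2}$. So the last term of \eqref{eq:rec} is at most $Ce^{-cR^2}$. Since $o(\cdot)$ is increasing, we conclude by using \eqref{eq:rec} with $R+5+\sqrt t$ in place of $R$.
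\end{proof}

\subsection{Proof of Theorem \ref{theo:comp}}

\subsubsection{Smallness of the shear stress}
Fix an admissible $W$, a point $a\in n\Ka$ and a scale $R_0\le R\le Cn$, where $R_0$ is a large constant. For a random variable $U$ and a number $V$ we write
\[
U\lesssim V\qquad\text{if}\qquad\EE_W|U|\le CV\log^CR .
\]
By Proposition \ref{prop:osc} we have $\Omega(a,CR)^2\lesssim1$, so the factors $\Omega$ in Lemma \ref{lem:det} disappear in this notation. We use three smaller scales,
\[
\ell=R^{1/23},\qquad w=\ell^{11},\qquad L=\ell^{19}.
\]
Let $\lambda^<=\lambda-\lambda_\ell$. Then $\nabla\lambda^<(v)=\vartheta(v/\ell)\,v/|v|^2$, where $\vartheta(v)=1-v\cdot\nabla\lambda_1(v)$ is smooth, vanishes for $|v|\ge1$, and satisfies $\vartheta(0)=1$. For a field $A(x)$ of real $2\times2$ matrices define
\[
\Sa[A]=\iint_{x\ne y}\frac{v\cdot A(x)v}{|v|^2}\,\vartheta(v/\ell)\,d\nu(x)\,d\nu(y),\qquad v=x-y .
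\]
This depends only on the symmetric part of $A$.

Let $A_1=\left(\begin{smallmatrix}0&-2\\1/2&0\end{smallmatrix}\right)$. The maps $e^{tA_1}$ preserve area and the norm $\|x\|=((\mathrm{Re}\,x)^2+4(\mathrm{Im}\,x)^2)^{1/2}$. Let $\chi$ be a smooth non-increasing function of $\|x\|$ which equals $1$ on $E_-=\{\|x\|\le L-w\}$, vanishes outside $E_+=\{\|x\|\le L\}$, and satisfies $|\nabla^j\chi|\le C_jw^{-j}$.

\begin{lemma}\label{lem:ellipse}
If $u\in B(a,R)$ and $B(u,L)\subset B(0,n)$, then $\Sa[\chi(\cdot-u)A_1]\lesssim L^2\ell^{-2}$.
\end{lemma}

\begin{proof}
We use coordinates centred at $u$. Let $t=\pm\ell^{-4}$ and $T=e^{tA_1}$. The layer $\mathcal L=\{x:\,|\|x\|-L|\le2w\}$ has area at most $CLw$. The scales were chosen so that
\begin{equation}\label{eq:scales}
|t|L^2\ell^{-2}=t^2L^2\ell^2=Lw\ell^2=(L/w)^4=\ell^{32}.
\end{equation}

\paragraph{Step 1: a random move.}
Give the particles independent marks $\tau_j$, uniform on $(0,1)$, and denote the average over the marks by $\mathsf E$. Put $x_j'=Tx_j$ if $\chi(x_j)>\tau_j$, and $x_j'=x_j$ otherwise. For fixed marks, $\mathbf x\mapsto\mathbf x'$ is a bijection which preserves Lebesgue measure. Hence $\EE_W[e^{-\beta(\Ha'-\Ha)}W'/W]=1$, where primes denote values at $\mathbf x'$. Jensen's inequality for $\mathsf E$ and the bound $y_+\le e^y$ give
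\begin{equation}\label{eq:move}
\EE_W\left[\left(-\beta\,\mathsf E[\Ha'-\Ha]+\mathsf E\log(W'/W)\right)_+\right]\le1 .
\end{equation}
With $\chi_1=\chi$ and $\chi_0=1-\chi$, let
\[
J[\phi](x,y)=\sum_{i,j\in\{0,1\}}\chi_i(x)\chi_j(y)\left(\phi(T^ix-T^jy)-\phi(x-y)\right).
\]
The move preserves $m$ and takes place where $\zeta=0$. So $\int J[\lambda](x_j,y)\,dm(y)$ is the mean change in the confining energy of $x_j$, and $\iint J[\lambda]\,dm\,dm=0$. It follows that
\begin{equation}\label{eq:dH}
\mathsf E[\Ha'-\Ha]=-\frac12\iint_{x\ne y}\left(J[\lambda_\ell]+J[\lambda^<]\right)d\nu\,d\nu .
\end{equation}

\paragraph{Step 2: the weight.}
For $z\in\CC$ and $r\ge\eta$, let $\phi(x)=\lambda_r(z-Tx)-\lambda_r(z-x)$. We have $|\phi|\le C\log L$ on $E_+$ and $\int\chi\phi\,dm=0$. Therefore $h_r'(z)-h_r(z)$ differs from $\int\chi\phi\,d\nu$ by at most $C|\nu|(\mathcal L)\log L$. Also
\[
|\Delta(\chi\phi)(x)|\le C\left(w^{-2}\log L+(1+|z-x|)^{-2}+(1+|z-Tx|)^{-2}\right)1_{E_+}(x).
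\]
Lemma \ref{lem:det} now bounds $|h_r'(z)-h_r(z)|$ by $C\Omega(a,2R)(Lw+(L/w)^2)\log L$, simultaneously for all $z$, $r$ and marks. Thus $\mathsf E\log(W'/W)\lesssim\ell^{32}$.

\paragraph{Step 3: the long-range energy.}
The kernel $J[\lambda_\ell]$ satisfies the hypothesis of Lemma \ref{lem:det}(iii), and $\Delta_x\Delta_yJ[\lambda_\ell]$ is supported in $\{|x|,|y|\le2L\}$. On $E_-\times E_-$ the kernel equals $\lambda_\ell(Tv)-\lambda_\ell(v)$, whose fourth derivatives are at most $C|t|(\ell+|v|)^{-4}$. This region contributes $C|t|L^2\ell^{-2}$ to $\iint(\Delta_x\Delta_yJ[\lambda_\ell])^*$.

Elsewhere the kernel vanishes unless one variable lies in $E_+$ and the other outside $E_-$. There Leibniz's rule and \eqref{eq:moll} give
\[
|\Delta_x\Delta_yJ[\lambda_\ell]|\le Cw^{-4}\log L+C\sum_{i,j\in\{0,1\}}(\ell+|T^ix-T^jy|)^{-4}.
\]
The first term contributes $C(L/w)^4\log L$. Since $T$ preserves area and $E_\pm$, the second contributes at most $C\int_{E_+}(\ell+\mathrm{dist}(x,E_-^c))^{-2}dx\le CLw$. Finally, on the diagonal $|J[\lambda_\ell](x,x)|\le C1_{\mathcal L}(x)\log L$. By \eqref{eq:scales}, $\iint_{x\ne y}J[\lambda_\ell]\,d\nu\,d\nu\lesssim\ell^{32}$.

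\paragraph{Step 4: the short-range energy.}
All terms of $J[\lambda^<](x,y)$ vanish unless $|\|x\|-\|y\||\le2\ell$. If $x\notin\mathcal L$, this forces $\chi(y)=\chi(x)\in\{0,1\}$, so that
\[
J[\lambda^<](x,y)=\chi(x)\left(\lambda^<(Tv)-\lambda^<(v)\right)=t\chi(x)\frac{v\cdot A_1v}{|v|^2}\vartheta(v/\ell)+\Oa\left(t^2\chi(x)1_{\{|v|\le2\ell\}}\right).
\]
By Lemma \ref{lem:det}(i), the error contributes $\lesssim t^2L^2\ell^2$.

For $x\in\mathcal L$ we use $|J[\lambda^<](x,y)|\le C\sum_{i=-1}^1\log^+(2\ell/|T^ix-y|)$ and integrate against $|\nu|\otimes|\nu|$ off the diagonal. Pairs of particles with $|T^ix-y|<1$ are handled by \eqref{eq:close}, and everything else by Lemma \ref{lem:det}(i). The result is $\lesssim Lw\ell^2$. The same bound holds for the part of $\Sa[\chi A_1]$ with $x\in\mathcal L$.

Altogether, \eqref{eq:dH} gives $\mathsf E[\Ha'-\Ha]+\frac t2\Sa[\chi A_1]\lesssim\ell^{32}$. By \eqref{eq:move} and Step 2, $(t\Sa[\chi A_1])_+\lesssim\ell^{32}$. Using both signs of $t$ we obtain $\Sa[\chi A_1]\lesssim\ell^{36}=L^2\ell^{-2}$.
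\end{proof}

For a vector field $\psi$, let $K_\psi(x,y)=(\psi(x)-\psi(y))\cdot\nabla\lambda(x-y)$.

\begin{lemma}\label{lem:ani}
If $\psi$ is smooth, supported in $B(a,R)$, and $|\nabla^j\psi|\le CR^{1-j}$ for $0\le j\le3$, then
\[
\iint_{x\ne y}K_\psi\,d\nu\,d\nu+\frac12\sum_j\dv\psi(x_j)\lesssim R^2\ell^{-2}.
\]
\end{lemma}

\begin{proof}
Split $\lambda=\lambda_\ell+\lambda^<$ in $K_\psi$. The first kernel vanishes on the diagonal and is harmonic in each variable outside $B(a,2R)$. Its image under $\Delta_x\Delta_y$ is at most $C(\ell+|v|)^{-4}$. By Lemma \ref{lem:det}(iii) it contributes $\lesssim R^2\ell^{-2}$. By Taylor's formula, the second kernel contributes $\Sa[\nabla\psi]$, up to an error $\lesssim R\ell^3\le R^2\ell^{-2}$.

Let $A_2$ be the conjugate of $A_1$ by the rotation through $\pi/4$. Lemma \ref{lem:ellipse} holds for $A_2$ with the rotated cutoff. The symmetric parts of $A_1$ and $A_2$ span the traceless symmetric matrices. Hence
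\[
\Sa[\nabla\psi]=\tfrac12\Sa[(\dv\psi)I]+\Sa[\phi_1A_1]+\Sa[\phi_2A_2],
\]
with $\phi_i$ supported in $B(a,R)$ and $|\phi_i|+R|\nabla\phi_i|\le C$. Restoring the diagonal and using Lemma \ref{lem:det}(iii), we get
\[
\Sa[(\dv\psi)I]+\sum_j\dv\psi(x_j)=\iint\dv\psi(x)\,\vartheta(v/\ell)\,d\nu\,d\nu\lesssim R^2\ell^{-2}.
\]

The two remaining terms are treated alike, so consider the first. Let
\[
\widetilde\phi(x)=\Big(\int\chi\Big)^{-1}\int_{|u|\le n-L}\phi_1(u)\chi(x-u)\,du .
\]
Averaging Lemma \ref{lem:ellipse} over $u$ gives $\Sa[\widetilde\phi A_1]\lesssim R^2\ell^{-2}$. The difference $\phi_1-\widetilde\phi$ is bounded, is supported in $B(a,2R)$, and is at most $CL/R$ on $B(0,n-2L)$. If $B(a,2R)$ is not contained in this last disc, then $R\ge cn$ and Lemma \ref{lem:det}(iv) applies to the rest. In all cases
\[
|\Sa[(\phi_1-\widetilde\phi)A_1]|\le C\ell^2\,\Omega(a,3R)\int|\phi_1-\widetilde\phi|\,d|\nu|\lesssim\ell^2RL=R^2\ell^{-2}.\qedhere
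\]
\end{proof}

\subsubsection{Approximate integration by parts}

\begin{proposition}\label{prop:ward}
Let $a\in n\Ka$ and $\eta\le r\le\epsilon_0n$. There are a derivation $\partial_a=\sum_j\psi(x_j)\cdot\nabla_{x_j}$ and a random variable $\mathcal E_a$ such that
\begin{equation}\label{eq:ward}
\EE\left[(h_r(a)-\alpha_\beta)U\right]=\beta^{-1}\EE[\partial_aU]+\EE[\mathcal E_aU]
\end{equation}
for every $U\in C^1(\CC^N)$ which has polynomial growth together with its gradient. Moreover, for all admissible $W$, $b\in n\Ka$ and $\eta\le r'\le r$,
\begin{equation}\label{eq:warderr}
\EE_W|\mathcal E_a|+\EE_W\left|\beta^{-1}\partial_ah_{r'}(b)-C_{r,r'}(a-b)\right|\le Cr^{-1/12}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi_*$ be a smooth cutoff which equals $1$ near $\overline\DD$ and is supported in $B(0,1+\epsilon_0)$. We take
\[
\psi(x)=\tfrac12\chi_*(x/n)\,\nabla\left(\lambda_r(x-a)+\log|N-x\bar a|\right).
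\]
In $B(0,n)$ its divergence is $\pi\rho_r(\cdot-a)$, and on the circle $|x|=n$ its outer normal component is $1/(2n)$. Thus
\begin{equation}\label{eq:div}
\dv(\psi m)=\rho_r(x-a)\,dx-(\text{uniform probability measure on }|x|=n).
\end{equation}
Also $|\nabla^j\psi(x)|\le C_j(1+r+|x-a|)^{-1-j}$. A dyadic partition of unity around $a$ therefore gives $\psi=\sum_R\psi^R$, where $R=2^i\max(r,R_0)\le Cn$ with $i\ge0$, and each $R^2\psi^R$ satisfies the hypothesis of Lemma \ref{lem:ani}.

The density $e^{-\beta\Ha}$ is locally in $W^{1,1}$, so that
\[
\EE[\partial_aU]=\EE\Big[U\Big(\beta\,\partial_a\Ha-\sum_j\dv\psi(x_j)\Big)\Big].
\]
This is \eqref{eq:ward} with
\[
\mathcal E_a=h_r(a)-\alpha_\beta-\partial_a\Ha+\beta^{-1}\sum_j\dv\psi(x_j).
\]
We have $\partial_a\Ha=-\frac12\sum_{i\ne j}K_\psi(x_i,x_j)+\sum_j\psi(x_j)\cdot x_j$. By \eqref{eq:div},
\[
\int K_\psi(x,y)\,dm(y)=\psi(x)\cdot(x-\nabla\zeta(x))-\lambda_r(x-a)+\log(|x|\vee n).
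\]
Substituting $\sum_j\delta_{x_j}=\nu+m$ then leads to
\begin{equation}\label{eq:DH}
\partial_a\Ha=h_r(a)-\frac12\iint_{x\ne y}K_\psi\,d\nu\,d\nu+\sum_j\left(\psi\cdot\nabla\zeta(x_j)-\log^+\frac{|x_j|}n\right).
\end{equation}

In what follows, errors are measured in $L^1(\PP_W)$. We have $\int\dv\psi\,dm=1$, while Lemma \ref{lem:det}(ii) gives $\int\dv\psi^R\,d\nu\lesssim R^{-2}$. Hence $\sum_j\dv\psi(x_j)=1+\Oa(r^{-1})$. Since $2/23>1/12$, summing Lemma \ref{lem:ani} over $R$ gives
\[
-\frac12\iint_{x\ne y}K_\psi\,d\nu\,d\nu=\frac14+\Oa(r^{-1/12}).
\]
The summand in the last term of \eqref{eq:DH} vanishes in $B(0,n)$. At $|x|=n+d$, both of its terms equal $d/n+\Oa(d^2/N)$, so it is $\Oa(\zeta(x)/N)$. By Lemma \ref{lem:det}(iv) and Proposition \ref{prop:osc}, the sum is $\Oa(n^{-1}\log^2n)$. As $\alpha_\beta=\frac1\beta-\frac14$, this proves the bound on $\mathcal E_a$.

Finally, $\partial_ah_{r'}(b)=\int\psi\cdot\nabla\lambda_{r'}(\cdot-b)\,d(m+\nu)$. By \eqref{eq:div}, the integral against $m$ is exactly $\beta C_{r,r'}(a-b)$. The Laplacian of $\psi^R\cdot\nabla\lambda_{r'}(\cdot-b)$ is supported in $B(a,R)$ and bounded by $C\sum_{j=0}^2R^{-1-j}(1+|x-b|)^{j-3}$. By Lemma \ref{lem:det}(ii), the piece $\psi^R$ contributes $\lesssim R^{-1}$ to the integral against $\nu$. Summing over $R$ completes the proof.
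\end{proof}

\subsubsection{Interpolation}
Let $F$ be as in Theorem \ref{theo:comp}, with the measures $\mu_j$ transported to $n\Ka$. Its first and second derivatives at a bounded function $\phi$ are signed measures $F'(\phi)$ on $n\Ka$ and $F''(\phi)$ on $(n\Ka)^2$.

\begin{lemma}\label{lem:ibp}
Let $\eta\le r\le\epsilon_0n$ and $Y=uh_r+u'h_\eta+\phi$, where $|u|,|u'|\le1$ and $\phi$ is bounded, measurable and deterministic. Then, uniformly in $\phi$,
\[
\EE\int(h_r(a)-\alpha_\beta)\,F'(Y)(da)=\EE\iint(uC_{r,r}+u'C_{r,\eta})(a-b)\,F''(Y)(da,db)+\Oa\big(r^{-1/12}\,\EE[F(Y)]\big).
\]
\end{lemma}

\begin{proof}
Let $\varpi_j(a)=e^{q_jY(a)}/\int e^{q_jY}d\mu_j$. Then $F'(Y)(da)=\sum_jU_{j,a}\,\mu_j(da)$, where $U_{j,a}=q_j(\partial_jf)F(Y)\varpi_j(a)$. Apply \eqref{eq:ward} to $U_{j,a}$, integrate against $\mu_j(da)$ and sum over $j$. Write
\[
\beta^{-1}\partial_aY(b)=(uC_{r,r}+u'C_{r,\eta})(a-b)+\mathcal E_{a,b}.
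\]
By the chain rule, the first term produces the stated main term. The remainder is at most
\[
C\sum_j\int\EE\Big[F(Y)\varpi_j(a)\Big(|\mathcal E_a|+|\mathcal E_{a,a}|+\sum_i\int\varpi_i(b)\,|\mathcal E_{a,b}|\,\mu_i(db)\Big)\Big]\mu_j(da).
\]
The logarithms of $F(Y)$ and $\varpi_j(a)$ are Lipschitz functions of $Y$ in the supremum norm. So $F(Y)\varpi_j(a)$ and $F(Y)\varpi_j(a)\varpi_i(b)$ are admissible weights, with $\Lambda'$ depending only on $p$ and $\Lambda$. By \eqref{eq:warderr}, each error variable may be replaced by $Cr^{-1/12}$. We conclude using $\int\varpi_j\,d\mu_j=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:comp}]
Let $r=\epsilon n$, take $\Phi_r$ independent of the gas, and set $Y_t=\sqrt t\,(h_r-\alpha_\beta)+\sqrt{1-t}\,\Phi_r$. For $0<t<1$,
\[
\frac d{dt}\EE[F(Y_t)]=\EE\int\left(\frac{h_r(a)-\alpha_\beta}{2\sqrt t}-\frac{\Phi_r(a)}{2\sqrt{1-t}}\right)F'(Y_t)(da).
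\]
Apply Lemma \ref{lem:ibp} to the first term, conditionally on $\Phi_r$, and Gaussian integration by parts to the second. Both have the main term $\frac12\EE\iint C_{r,r}(a-b)F''(Y_t)(da,db)$, and these cancel. Hence
\[
\Big|\frac d{dt}\log\EE[F(Y_t)]\Big|\le Ct^{-1/2}r^{-1/12},
\]
and integration over $t$ gives \eqref{eq:comp}.
\end{proof}

\subsection{Removing the smoothing: proof of Corollary \ref{cor:main}}
We have $h\le h_\eta+\eta^2/2$ by \eqref{eq:moll}, and $e^{qh_\eta}\le\rho_\eta*e^{qh}$ by Jensen's inequality. So for any disc $D'$ with $\overline{D'}\subset D$,
\begin{equation}\label{eq:sandwich}
(1-o(1))\int_{D'}g\,e^{qH_{N,\eta/n}}\le\int_Dg\,e^{qH_N}\le e^{q\eta^2/2}\int_Dg\,e^{qH_{N,\eta/n}},
\end{equation}
with a deterministic $o(1)$. Take $\eta=1$ and apply Theorem \ref{theo:comp} with $p=1$ and $f(y)=ky$ to the outer terms. The two resulting Gaussian moments are comparable, because the covariance of $X$ is translation invariant and $D$ is a finite union of translates of subsets of $D'$. This proves (i).

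For (ii), let $a_j=nw_j$ and $W=\exp\sum_j2s_jh_1(a_j)$. Theorem \ref{theo:comp} with point masses gives
\[
\EE[W]\asymp\exp\Big(2\sum_{i,j}s_is_jC_{1,1}(a_i-a_j)\Big),\qquad C_{1,1}(v)=\beta^{-1}\log\frac n{1+|v|}+\Oa(1).
\]
It remains to see that $\EE_W\exp\sum_j2s_j(h-h_1)(a_j)\asymp1$. The upper bound is \eqref{eq:moll}. The lower bound follows from Jensen's inequality, since
\[
\EE_W[(h_1-h)(a_j)]\le\EE_W\sum_i\log^+\frac1{|x_i-a_j|}\le C
\]
by \eqref{eq:close}, Lemma \ref{lem:det}(i) and Proposition \ref{prop:osc}. \qed

\subsection{Proof of Theorem \ref{theo:main}}
Let $\mom^\eta$ be the moment of moments with $H_N$ replaced by $H_{N,\eta/n}$. It suffices to prove (i)--(iii) for $\mom^\eta$, for each fixed $\eta\in(0,1]$, with positive constants $\kappa^\eta$ and $c^\eta$ independent of $D$ and $g$. Indeed, divide $\mom_{\beta,N}$ by the claimed expression with these constants. By \eqref{eq:sandwich} with $D'\uparrow D$, all limit points of the ratio lie in $[1,e^{kq\eta^2/2}]$. Hence $\kappa^\eta$ and $c^\eta$ have positive finite limits as $\eta\to0$, and the asymptotics hold with these limits.

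Fix discs $D_1,D_2$ with $\overline D\subset D_1$, $\overline{D_1}\subset D_2$ and $\Ka:=\overline{D_2}\subset\DD$. For fixed $r\ge1$ and large $N$, the field $h_\eta-h_r$ coincides on $n\Ka$ with
\[
\phi_{\eta,r}(b)=\sum_j(\lambda_\eta-\lambda_r)(b-x_j)-\frac1\pi\int(\lambda_\eta-\lambda_r)\le\frac{r^2}2 .
\]
This depends only on the points in $B(b,r)$, and so is defined for infinite configurations too. We also put
\[
\Aa_{\eta,r}(y)=N^{-y^2/(4\beta)}\exp\left(y\alpha_\beta+y^2C_{r,\eta}(0)-\tfrac12y^2C_{r,r}(0)\right),
\]
which does not depend on $N$.

\subsubsection{The subcritical and critical regimes}
For every $\beta$, the orders of magnitude follow from Corollary \ref{cor:main}(i) and Lemma \ref{lem:gauss}. Now let $\beta$ be regular and $1<k\le\sigma^{-2}$. Put $\omega_N=1$ if $k<\sigma^{-2}$ and $\omega_N=\log N$ if $k=\sigma^{-2}$. By Lemma \ref{lem:gauss}, the limit
\[
\mathcal I=\lim_{N\to\infty}\omega_N^{-1}\,\EE\Big[\Big(\int_Dg\,dM_{\gamma,r/n}\Big)^k\Big]
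\]
is independent of the fixed number $r$. It is the coefficient in Theorem \ref{theo:main}(i) or (ii), without the factor $\kappa_\beta(s)^k$.

\paragraph{Step 1: decoupling the large scales.}
Fix $r\ge1$ and a grid of squares of side $R$. Let $[a]$ be the centre of the square containing $a$, and let $\widehat\Phi(a)=\Phi_r([a])$, independent of the gas. The function $\widetilde C=C_{r,\eta}-C_{r,r}$ is compactly supported and independent of $N$. Define
\begin{align*}
Y_t&=\sqrt t\,(h_r-\alpha_\beta)+\sqrt{1-t}\,\widehat\Phi+h_\eta-h_r,\\
\mu_t(da)&=N^{-1}1_{nD}(a)\,g(a/n)\exp\left(qY_t(a)-\tfrac12q^2C_{r,r}(0)-\sqrt t\,q^2\widetilde C(0)\right)da,
\end{align*}
and let $Z_t$ be the total mass of $\mu_t$. The second derivative of $Z_t^k$ with respect to the field is
\[
q^2k(k-1)Z_t^{k-2}\mu_t(da)\mu_t(db)+q^2kZ_t^{k-1}\mu_t(da)\delta_a(db).
\]
We differentiate in $t$ and use Lemma \ref{lem:ibp}, with $u=\sqrt t-1$ and $u'=1$, together with Gaussian integration by parts. The diagonal terms cancel against the derivative of the normalisation, and we are left with
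\begin{equation}\label{eq:deriv}
\frac d{dt}\EE[Z_t^k]=\frac{q^2k(k-1)}2\,\EE\left[Z_t^{k-2}\iint Q_t\,d\mu_t\,d\mu_t\right]+\Oa\left(t^{-1/2}r^{-1/12}\,\EE[Z_t^k]\right),
\end{equation}
where
\[
Q_t(a,b)=C_{r,r}(a-b)-C_{r,r}([a]-[b])+t^{-1/2}\widetilde C(a-b).
\]
The implied constant in \eqref{eq:deriv} is independent of $r$ and $R$.

Let $C'$ denote constants which may depend on $r$ and $R$. Since $|Q_t|\le C't^{-1/2}(1+|a-b|)^{-1}$, there is $R'=R'(r,R)$ such that $|Q_t|\le t^{-1/2}r^{-1/12}$ for $|a-b|\ge R'$. With $\Xi_t=\sup_b\mu_t(B(b,R'))$, Young's inequality gives
\[
\sqrt t\,Z_t^{k-2}\iint|Q_t|\,d\mu_t\,d\mu_t\le r^{-1/12}Z_t^k+C'Z_t^{k-1}\Xi_t\le2r^{-1/12}Z_t^k+C'\Xi_t^k .
\]
By H\"older's inequality, the bound $h_\eta-h_r\le r^2/2$, and Theorem \ref{theo:comp} for a point mass,
\[
\EE[\Xi_t^k]\le C'N^{-k-k\sigma^2}\int_{nD}\EE\left[e^{kqY_t(a)}\right]da\le C'N^{(k-1)(k\sigma^2-1)}=o(\omega_N).
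\]
Note that on the critical line it is the logarithm in $\omega_N$ which makes this term negligible. Gr\"onwall's lemma now yields
\begin{equation}\label{eq:gron}
\EE[Z_1^k]=e^{\Oa(r^{-1/12})}\,\EE[Z_0^k]+o(\omega_N).
\end{equation}

Let $\widehat M(da)=N^{-1}e^{q\widehat\Phi(a)-q^2C_{r,r}(0)/2}da$ and $\widehat Z=\int_{nD}g(a/n)\widehat M(da)$. The same computation applies to the interpolation between $\widehat\Phi$ and an independent copy of $\Phi_r$. In that case $\widetilde C$ and the error in \eqref{eq:deriv} are absent, and the threshold $r^{-1/12}$ may be replaced by any positive number. Hence
\begin{equation}\label{eq:hat}
\omega_N^{-1}\,\EE[\widehat Z^k]\to\mathcal I,\qquad\limsup_{N\to\infty}\omega_N^{-1}\,\EE[\widehat M(nD_2)^k]\le C,
\end{equation}
with $C$ independent of $R$. All these estimates are uniform in the position of the grid.

\paragraph{Step 2: averaging the small scales.}
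Consider the local observable $\Theta=e^{q\phi_{\eta,r}(0)}$. We have $Z_0=\int_{nD}g(a/n)\Theta(a)\widehat M(da)$. Since the density of $\widehat M$ is constant on each square,
\[
Z_0-\mathbf E[\Theta]\,\widehat Z=\int_{nD_1}v\,d\widehat M,
\]
where $v$ is obtained by averaging $1_{nD}\,g(\cdot/n)(\Theta-\mathbf E[\Theta])$ over the squares. The function $v$ is independent of $\widehat M$, and is bounded by a constant depending on $r$ but not on $R$. By Lemma \ref{lem:lln}, Fubini's theorem and the continuity of $g$, we can position the grid deterministically, for each $N$, so that
\begin{equation}\label{eq:v}
\lim_{R\to\infty}\limsup_{N\to\infty}N^{-1}\,\EE\int|v|^k=0 .
\end{equation}
H\"older's inequality gives
\[
\EE\Big|\int v\,d\widehat M\Big|^k\le\sup_{a\in nD_1}\EE_a\left[\widehat M(nD_1)^{k-1}\right]\cdot N^{-1}\,\EE\int|v|^k,
\]
where $\EE_a$ is the expectation tilted by $e^{q\widehat\Phi(a)-q^2C_{r,r}(0)/2}$.

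To bound the supremum, fix $\delta>0$ such that $D_2$ contains the $2\delta$-neighbourhood of $D_1$. By translation invariance, $\EE_a[\widehat M(B([a],\delta n))^{k-1}]$ does not depend on $a\in nD_1$. Integrating over $a$ shows that it is at most $|D_1|^{-1}\EE[\widehat M(nD_2)^k]$. Outside $B([a],\delta n)$ the Cameron--Martin shift is bounded, so this region contributes at most $C\EE[\widehat M(nD_2)^{k-1}]$. By \eqref{eq:hat}, the supremum is at most $C\omega_N$ for large $N$, with $C$ independent of $R$. Together with \eqref{eq:v}, \eqref{eq:hat} and Minkowski's inequality, this gives
\[
\lim_{R\to\infty}\limsup_{N\to\infty}\left|\omega_N^{-1}\,\EE[Z_0^k]-\mathbf E[\Theta]^k\,\mathcal I\right|=0 .
\]

\paragraph{Step 3: conclusion.}
The quantity $\EE[Z_1^k]=\Aa_{\eta,r}(q)^{-k}N^{-k\sigma^2}\mom^\eta$ does not depend on the grid. By \eqref{eq:gron} and Step 2, the upper and lower limits of $\mom^\eta/(\mathcal I\,\omega_NN^{k\sigma^2})$ are both of the form
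\[
e^{\Oa(r^{-1/12})}\left(\Aa_{\eta,r}(q)\,\mathbf E[\Theta]\right)^k .
\]
They are thus positive and finite, and letting $r\to\infty$ shows that they coincide. This proves (ii), and (i) for $k>1$, with
\begin{equation}\label{eq:kappa}
\kappa_\beta(s)=\lim_{\eta\to0}\lim_{r\to\infty}\Aa_{\eta,r}(2s)\,\mathbf E\left[e^{2s\phi_{\eta,r}(0)}\right].
\end{equation}
The functions $k\mapsto N^{-k\sigma^2}\mom^\eta$ are analytic and locally uniformly bounded in the strip $0<\mathrm{Re}\,k<\sigma^{-2}$. Vitali's theorem therefore extends (i) to $0<k\le1$.

For $\beta=2$, it is proved in \cite{WW} that $N^{-s^2/2}\EE[e^{2sH_N(z)}]\to(2\pi)^{s/2}/G(1+s)$ for $0<|z|<1$. Corollary \ref{cor:main}(ii) allows us to integrate this over $D$. Comparison with (i) at $k=1$ identifies $\kappa_2(s)$.

\subsubsection{The supercritical regime}
Let $k>\max(\sigma^{-2},\sigma^{-1})$, and put
\[
Z(U)=\int_{U\cap nD}g(a/n)e^{qh_\eta(a)}da,\qquad I(a,U)=N^{-k^2\sigma^2}\,\EE\left[e^{qh_\eta(a)}Z(U)^{k-1}\right].
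\]
Then $\mom^\eta=N^{-k}\EE[Z(\CC)^k]$, and
\begin{equation}\label{eq:root}
\EE[Z(U)^k]=N^{k^2\sigma^2}\int_{U\cap nD}g(a/n)I(a,U)\,da .
\end{equation}

\paragraph{Step 1: localisation.}
This step holds for every $\beta$. The integrands in Lemma \ref{lem:loc} are of the form \eqref{eq:F}, with $f$ linear and $p\le3$. By Theorem \ref{theo:comp}, the estimates \eqref{eq:loc1} and \eqref{eq:loc2} hold with $h_\eta$ and $Z$ in place of $\Phi_\eta$ and $\Za$. We combine them with the elementary inequalities, valid for $x>0$, $y\ge0$ and $\delta>0$,
\begin{align*}
0&\le(x+y)^{k-1}-x^{k-1}\le\delta x^{k-1}+C_\delta\,y^{k-1}&&(k>1),\\
0&\le x^{k-1}-(x+y)^{k-1}\le x^{k-1-\theta}y^\theta&&(k<1).
\end{align*}
This gives, uniformly in $a\in nD$ and in large $N$,
\begin{equation}\label{eq:I}
\begin{aligned}
I(a,U)&\le C&&\text{if }|U\cap B(a,1)\cap nD|\ge1,\\
|I(a,U)-I(a,\CC)|&\le o_R(1)&&\text{if }U\supset B(a,\sqrt R),
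\end{aligned}
\end{equation}
where $o_R(1)\to0$ as $R\to\infty$. For $k=1$ the second line is trivial.

We also have $I(a,\CC)\ge c$. For $k\ge1$ this follows from \eqref{eq:loc1}. For $k<1$, tilt the gas by $e^{qh_\eta(a)}Z(B(a,1))^{k-1}$. By \eqref{eq:loc1} and \eqref{eq:loc2}, the ratio $Z(B(a,1)^c)/Z(B(a,1))$ then has a bounded moment of order $\theta$, and Markov's inequality gives the claim. By \eqref{eq:root} and \eqref{eq:sandwich}, $\mom_{\beta,N}(k,s)\asymp N^{k^2\sigma^2-k+1}$ for all $\beta$.

Let $R\ge4$ and $\mathcal U=\{u:B(u,R)\subset nD\}$. Apply \eqref{eq:root} to $U=B(u,R)$, integrate over $u\in\mathcal U$, and exchange the two integrals. For fixed $a$, all but a fraction $\Oa(R^{-1/2})$ of the centres $u\in B(a,R)$ satisfy $B(u,R)\supset B(a,\sqrt R)$. The points $a$ within distance $2R$ of the boundary of $nD$ have area $\Oa(nR)$. So \eqref{eq:I} gives
\begin{equation}\label{eq:balls}
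\EE[Z(\CC)^k]=\frac1{\pi R^2}\int_{\mathcal U}\EE\left[Z(B(u,R))^k\right]du+\left(o_R(1)+\Oa(R/n)\right)N^{1+k^2\sigma^2}.
\end{equation}

\paragraph{Step 2: a single microscopic disc.}
For $u\in\mathcal U$, let $F(\phi)=(\int_{B(u,R)}e^{q\phi})^k$ and $Y_t=t(h_r-\alpha_\beta)+h_\eta-h_r$. The measure $F''$ has total mass $k^2q^2F$ and total variation at most $CF$. On $B(0,2R)$, the functions $C_{r,r}$ and $C_{r,\eta}$ are constant up to $\Oa(R/r)$. Lemma \ref{lem:ibp} therefore gives
\[
\frac d{dt}\log\EE[F(Y_t)]=k^2q^2\left((t-1)C_{r,r}(0)+C_{r,\eta}(0)\right)+\Oa\left(r^{-1/12}+R/r\right).
\]
Integrating over $t\in[0,1]$ we find
\[
\EE[F(h_\eta)]=e^{\Oa(r^{-1/12}+R/r)}\,\Aa_{\eta,r}(kq)\,N^{k^2\sigma^2}\,\EE[\Theta(u)],
\]
where now $\Theta=(\int_{B(0,R)}e^{q\phi_{\eta,r}})^k$. This is again a local observable.

\paragraph{Step 3: conclusion.}
If $\beta$ is regular, Lemma \ref{lem:lln} implies that
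\[
N^{-1}\int_{\mathcal U}g(u/n)^k\,\EE[\Theta(u)]\,du\to\mathbf E[\Theta]\int_Dg^k .
\]
By \eqref{eq:balls} and Step 2, the upper and lower limits of $\mom^\eta/(N^{k^2\sigma^2-k+1}\int_Dg^k)$ are both of the form
\[
e^{\Oa(r^{-1/12}+R/r)}\,\frac{\Aa_{\eta,r}(kq)\,\mathbf E[\Theta]}{\pi R^2}+o_R(1).
\]
They are positive and finite by Step 1. Letting $r\to\infty$ and then $R\to\infty$ shows that they coincide. This proves (iii), with
\begin{equation}\label{eq:c}
c_\beta(k,s)=\lim_{\eta\to0}\lim_{R\to\infty}\lim_{r\to\infty}\frac{\Aa_{\eta,r}(2ks)}{\pi R^2}\,\mathbf E\left[\left(\int_{B(0,R)}e^{2s\phi_{\eta,r}(b)}db\right)^k\right].
\end{equation}
The innermost limit exists because $\EE[F(h_\eta)]$ in Step 2 does not depend on $r$. Since every $\beta\le2$ is regular, the proof of Theorem \ref{theo:main} is complete. \qed

\appendix

\section{Localisation of supercritical Gaussian moments}\label{app:loc}
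We prove Lemma \ref{lem:loc}. The localisation was anticipated in \cite[Appendix C]{KW}. Here $n$ may be any large real number. The covariance of $q\Phi_\eta$ is $\gamma^2\log\frac n{1+|a-b|}+\Oa(1)$, and $N^{k^2\sigma^2}=n^{k^2\gamma^2/2}$.

On $B(a,1)$ this covariance is constant up to $\Oa(1)$. The Cameron--Martin formula and Lemma \ref{lem:gauss}(i) show that the left side of \eqref{eq:loc1} is comparable to
\[
n^{\gamma^2/2}\,n^{(k-1)\gamma^2}\,n^{(k-1)^2\gamma^2/2}=n^{k^2\gamma^2/2}.
\]

For \eqref{eq:loc2}, write $\mathsf m_\theta(n)=\EE[\Za(\CC)^\theta]$, and let $U_\varrho=\{b:\varrho\le|b-a|<2\varrho\}$ for $1\le\varrho\le2n$. On $U_\varrho\cap nD$ we compare the field with the sum of a translate of the field with parameter $C\varrho$ and an independent Gaussian constant. Lemma \ref{lem:gauss}(i) gives
\[
\EE[\Za(U_\varrho)^\theta]\le C(n/\varrho)^{\theta^2\gamma^2/2}\,\mathsf m_\theta(C\varrho).
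\]
Since $k-1-\theta\le0$, Jensen's inequality bounds $\Za(B(a,1))^{k-1-\theta}$ by $Ce^{(k-1-\theta)q\overline\Phi}$, where $\overline\Phi$ is the mean of $\Phi_\eta$ over $B(a,1)\cap nD$. The Cameron--Martin formula then gives
\begin{align*}
\EE\left[e^{q\Phi_\eta(a)}\Za(B(a,1))^{k-1-\theta}\Za(U_\varrho)^\theta\right]
&\le Cn^{(k-\theta)^2\gamma^2/2}(n/\varrho)^{\theta(k-\theta)\gamma^2}\,\EE[\Za(U_\varrho)^\theta]\\
&\le Cn^{k^2\gamma^2/2}\,\varrho^{-\gamma^2(k\theta-\theta^2/2)}\,\mathsf m_\theta(C\varrho).
\end{align*}
It suffices to show that the product of the last two factors is $\Oa(\varrho^{-c})$. We can then sum over $\varrho=2^iR$, by subadditivity if $\theta\le1$ and by Minkowski's inequality otherwise. There are three cases.
\begin{itemize}
\item $k<1$. Then $k\gamma>2$ and $2/\gamma<1$. Subadditivity over unit squares gives $\mathsf m_{2/\gamma}(n)\le Cn^4$. By Jensen's inequality, $\mathsf m_\theta(n)\le Cn^{2\gamma\theta}$ for $\theta\le2/\gamma$. The exponent of $\varrho$ is $\theta\gamma(2-k\gamma+\theta\gamma/2)$, which is negative for small $\theta$.
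\item $k>1$ and $\theta=k-1\le\max(1,4/\gamma^2)$. By Jensen's inequality and, when $\theta>1$, Lemma \ref{lem:gauss}, we have $\mathsf m_\theta(n)\le Cn^{\theta(2+\gamma^2/2)}\log n$. The exponent of $\varrho$ is $\theta(2-k\gamma^2/2)<0$.
\item $\theta=k-1>\max(1,4/\gamma^2)$. By induction on $\lceil k\rceil$, the lemma holds with $k-1$ in place of $k$. Integrating its two estimates over $a$, with $R=1$, gives $\mathsf m_\theta(n)\le Cn^{2+\theta^2\gamma^2/2}$. The exponent of $\varrho$ is $2-\theta\gamma^2<0$. \qed
\end{itemize}

\section{A law of large numbers for local observables}\label{app:lln}
We prove Lemma \ref{lem:lln} from three published results.
\begin{itemize}
\item[(a)] (\cite[Theorem 1]{LS17}) The tagged empirical field $\overline P_N=\pi^{-1}\int_\DD\delta_{(z,\{x_j-nz\}_j)}dz$ satisfies a large deviation principle at speed $N$ with a good rate function. This function is finite only if the tag $z$ is uniform and the conditional laws $\overline P^z$ are stationary, and it then equals $\int_\DD(\mathcal F_\beta(\overline P^z)-\min\mathcal F_\beta)\,dz$.
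\item[(b)] (\cite{ALOV}) Homogeneous real stable polynomials with non-negative coefficients are strongly log-concave. A homogeneous multiaffine strongly log-concave polynomial remains strongly log-concave when its coefficients are raised to a power in $(0,1]$.
\item[(c)] (\cite{CGM}) Suppose that a law on the $N$-element subsets of a finite set has a strongly log-concave generating polynomial. If a function $T$ changes by at most $\delta$ when one element is exchanged, then $\PP(|T-\EE T|\ge t)\le2e^{-c_0t^2/(N\delta^2)}$, where $c_0>0$ is an absolute constant.
\end{itemize}

\paragraph{Regularity for $\beta\le2$.}
Restrict the particles to a finite grid in $\CC$. For $\beta=2$, the Cauchy--Binet formula shows that the generating polynomial is a multiple of $\det(\sum_xt_xv_xv_x^*)$, where $v_x=e^{-|x|^2/2}(1,x,\dots,x^{N-1})^{\mathsf T}$. This polynomial is real stable. The weights for general $\beta$ are the $\beta/2$-th powers of these weights, so (b) and (c) apply when $\beta\le2$.

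Let $\Theta$ be a local observable. The average $T_N=\int\Theta\,d\overline P_N$ is a bounded continuous function of the particles, and it changes by at most $C/N$ when one of them moves. Refining and enlarging the grid, we obtain for the gas \eqref{eq:gas} that
\[
\PP(|T_N-\EE T_N|>t)\le2e^{-ct^2N}.
\]
If $P$ minimises $\mathcal F_\beta$, the lower bound in (a) gives $\PP(|T_N-\int\Theta\,dP|<t)\ge e^{-o(N)}$ for each $t>0$. The two estimates force $\EE T_N\to\int\Theta\,dP$. This integral is therefore the same for all minimisers.

\paragraph{The law of large numbers.}
Let $\beta$ be regular, and let $\Theta_R$ be the average of the translates of $\Theta$ over $[0,R]^2$. Since $\mathcal F_\beta$ is affine, conditioning a minimiser $P$ on a translation-invariant event of positive probability gives another minimiser. By regularity, the conditional expectation of $\Theta$ given the invariant $\sigma$-field is thus $P$-almost surely $\mathbf E[\Theta]$. The ergodic theorem gives $\int|\Theta_R-\mathbf E[\Theta]|\,dP\to0$.

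On the compact zero set of the rate function, the continuous functionals
\[
\overline P\mapsto\int|\Theta_R-\mathbf E[\Theta]|\,d\overline P
\]
therefore tend to $0$ pointwise. By stationarity they are non-increasing along the powers of $2$, so the convergence is uniform by Dini's theorem. By the upper bound in (a), $\overline P_N$ lies in any given neighbourhood of the zero set with probability tending to $1$. This proves the lemma. \qed

\end{document}
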